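\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bk}{\Bbbk}
\newcommand{\gR}{\mathbf{R}}
\newcommand{\gC}{\mathbf{C}}
\newcommand{\gH}{\mathbf{H}}
\newcommand{\gM}{\mathbf{M}}
\newcommand{\gN}{\mathbf{N}}
\newcommand{\gP}{\mathbf{P}}
\newcommand{\gL}{\mathbf{L}}
\newcommand{\cat}[1]{\mathsf{#1}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\tw}{\otimes_{\vartheta}}
\newcommand{\irr}{\mathrm{irr}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
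\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Triple covers and secondary homological stability]{Triple covers and the optimal range of secondary homological stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the range of secondary homological stability for mapping class groups of oriented surfaces of genus $g$ with one boundary component. With integral coefficients the secondary stabilisation maps are epimorphisms in degrees $d<g$ and isomorphisms in degrees $d<g-1$, and for even $g\geq 2$ they are not epimorphisms in degree $d=g$. The range is obtained by letting Hurwitz spaces of triple covers act on moduli spaces of surfaces.
\end{abstract}

\maketitle

\section{Introduction}

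Let $\Sigma_{g,r}$ be a compact connected oriented surface of genus $g$ with $r$ boundary circles, and let $\Gamma_{g,r}$ be its mapping class group relative to the boundary. Adding a handle gives a homomorphism $\Gamma_{g-1,1}\to\Gamma_{g,1}$, and Harer \cite{Harer} discovered that the relative homology groups $H_d(\Gamma_{g,1},\Gamma_{g-1,1};\bZ)$ are zero when $g$ is large compared with $d$. After a series of improvements \cite{Boldsen,RWRes,GKRW} they are known to vanish for $3d<2g$, and this is sharp.

Beyond that line the relative groups are periodic. Galatius, Kupers and Randal-Williams \cite[Theorem A]{GKRW} constructed \emph{secondary stabilisation maps}
\[\varphi_*\colon H_{d-2}(\Gamma_{g-3,1},\Gamma_{g-4,1};\bZ)\lra H_d(\Gamma_{g,1},\Gamma_{g-1,1};\bZ),\]
which depend on the choice of a null-homotopy. (In negative genus all homology is taken to be zero.) They proved that $\varphi_*$ is onto for $d\leq\frac{3g-1}{4}$, that it is rationally onto for $d\leq\frac{4g-1}{5}$, and that in both cases it is an isomorphism one degree lower. Our main result replaces both slopes by $1$.

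\begin{MainThm}\label{thm:A}
Every choice of $\varphi_*$ is an epimorphism for $d\leq g-1$ and an isomorphism for $d\leq g-2$, with integral coefficients.
\end{MainThm}

Neither the slope nor the constant term can be improved.

\begin{MainThm}\label{thm:B}
If $g\geq2$ is even and $d=g$, then no choice of $\varphi_*$ is an epimorphism, even after tensoring with $\bQ$.
\end{MainThm}

Injectivity can also fail for $d=g-1$: when $(g,d)=(4,3)$ the source is $\bZ$ and the target is finite \cite[Theorem B (iii)]{GKRW}.

Theorem \ref{thm:A} carries over to surfaces with punctures and more boundary, and to twisted coefficients (Corollary \ref{cor:modules}). It also has the following consequences, of which the third settles the one case left open in \cite[Theorem B (v)]{GKRW}. In the fourth, $\mathrm{St}^{E_1}(g)$ is the $E_1$-Steinberg module of \cite[Section 3]{GKRW}, the top reduced homology of the complex of separating arcs in $\Sigma_{g,1}$.

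\begin{MainCor}\label{cor:C}\mbox{}
\begin{enumerate}[(i)]
\item $H_{2k+1}(\Gamma_{3k+1,1},\Gamma_{3k,1};\bZ)$ is cyclic for all $k\geq0$.
\item $H_{2k+2}(\Gamma_{3k+2,1},\Gamma_{3k+1,1};\bQ)\cong\bQ$ for all $k\geq0$.
\item $H_6(\Gamma_{7,1},\Gamma_{6,1};\bQ)\neq0$.
\item $H_0(\Gamma_{g,1};\mathrm{St}^{E_1}(g))=0$ for all $g\geq5$.
\end{enumerate}
\end{MainCor}

The closest later result is due to Randal-Williams \cite[Theorem A]{RWChrom}. Over a field of positive characteristic, and for any prescribed slope less than $1$, he shows that some finite sequence of higher-order stabilisation maps has an iterated cofibre with a vanishing line of that slope. His theorem applies to a large class of $E_2$-algebras, and does not say how many maps are needed. Theorem \ref{thm:A} shows that for mapping class groups the first two suffice for all these slopes at once, and over $\bZ$. In his language, Corollary \ref{cor:C} (iv) says that the stability Hopf algebra of the mapping class groups is zero in gradings above $4$.

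\section{Overview of the method}\label{sec:overview}

Let $\cat{MCG}$ be the groupoid $\bigsqcup_{g\geq0}\Gamma_{g,1}$, which is braided monoidal under boundary connected sum. For a commutative ring $\bk$ let $\gR=\gR_\bk$ be the differential graded algebra of $\bk$-chains on its nerve, a model for the algebra called $\overline{\gR}_\bk$ in \cite{GKRW}. It has an extra grading by the genus $g\geq0$, as will its modules. We write $H_{g,d}$ for homology in genus $g$ and degree $d$, and $S^{g,d}\otimes-$ for the shift by $(g,d)$. Tensor products over $\gR$ are derived. The braiding identifies $\cat{MCG}$ with its monoidal opposite, so a left module may be regarded as a right module.

Say that a module $\gN$ has \emph{no cells below the diagonal} if $H_{g,d}(\bk\otimes_\gR\gN)=0$ for $d<g$. For $\bk$ a field or $\bZ$ this means that, up to equivalence, $\gN$ has a filtration whose quotients are sums of modules $S^{g,d}\otimes\gR$ with $d\geq g$ \cite[Section 11]{Ek}.

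If $\sigma\in H_{1,0}(\gR)$ is the class of a point, then the cofibre $\gR/\sigma$ of multiplication by $\sigma$ has $H_{g,d}(\gR/\sigma)=H_d(\Gamma_{g,1},\Gamma_{g-1,1};\bk)$. The map $\varphi_*$ is induced by a module map $\varphi\colon S^{3,2}\otimes\gR_\bZ/\sigma\to\gR_\bZ/\sigma$. Its cofibre $\gC_\varphi$ has four cells, of bidegrees
\begin{equation}\label{eq:cells}
(0,0),\quad(1,1),\quad(3,3),\quad(4,4).
\end{equation}
We take the following as input.

\begin{theorem}[{\cite[Theorems 5.12 and 5.15, Corollary 3.5]{GKRW}}]\label{thm:input}\mbox{}
\begin{enumerate}[(i)]
\item $H_{g,d}(\gC_\varphi)=0$ for $4d<3g$.
\item For $r\geq1$, the left $\gR$-module $\gM^r=\bigoplus_gC_*(\Gamma_{g,r};\bk)$, on which $\gR$ acts at the first boundary circle, has no cells below the diagonal.
\item The trivial module $\bk$ has no cells below the diagonal.
\end{enumerate}
\end{theorem}

What we shall prove is a gap theorem, which makes no reference to $\varphi$.

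\begin{theorem}\label{thm:gap}
Let $\bk$ be a field and $\gN$ be an $\gR$-module with no cells below the diagonal. Suppose there are constants $s>\frac23$ and $C$ such that $H_{g,d}(\gN)=0$ for $d<sg-C$. Then $H_{g,d}(\gN)=0$ for $d<g$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By \eqref{eq:cells} and Theorem \ref{thm:input} (i), Theorem \ref{thm:gap} applies to $\gC_\varphi\otimes\bF_p$ for every prime $p$. The groups $H_{g,d}(\gC_\varphi)$ are finitely generated, so
\begin{equation}\label{eq:main}
H_{g,d}(\gC_\varphi)=0\quad\text{for }d<g.
\end{equation}
The long exact sequence of $\varphi$ now gives the result.
\end{proof}

To prove Theorem \ref{thm:gap} we consider surfaces with three marked intervals in their boundary. Triple branched covers of a rectangle can be glued to these, so the chains on their moduli spaces form a module over the chains on a Hurwitz space (Section \ref{sec:hurwitz}). This module is controlled by a complex of arcs, and in Section \ref{sec:conn} we show that the homological connectivity of that complex has slope $1$ in the genus. Below that slope the Hurwitz space is in turn controlled by the $12$-dimensional Fomin--Kirillov algebra, whose cohomology supports no periodicity of slope greater than $\frac23$ (Section \ref{sec:stability}). Theorem \ref{thm:B} is proved independently in Section \ref{sec:optimal}, using Witten's $4$-spin class.

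Several ingredients have precedents. Surfaces with two marked intervals, which correspond to double covers, were used by Harr, Vistrup and Wahl \cite{HVW} to prove ordinary stability with slope $\frac23$; our arc complex is a three-point version of their complex of disordered arcs. Koszul complexes for Hurwitz spaces are due to Ellenberg, Venkatesh and Westerland \cite{EVW}, and the link with braided Hopf algebras to Ellenberg, Tran and Westerland \cite{ETW}. The Fomin--Kirillov algebra and its action by twisted derivations come from \cite{FK,MS}. Its cohomology ring was computed by \c{S}tefan and Vay \cite{SV}, and contains a polynomial generator which in our gradings has the bidegree $(3,2)$ of $\varphi$. A matching pattern in the homology of Hurwitz spaces has been observed by Ma \cite{Ma}. We need only a few facts about this algebra, but in every characteristic, and we prove them directly.

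\section{Mapping class groups as a module over Hurwitz spaces}\label{sec:hurwitz}

\subsection{Marked surfaces and arcs}

A \emph{marked surface} is a compact connected oriented surface $S$ with three distinct points $b_0,b_1,b_2\in\partial S$. A boundary circle is \emph{marked} if it contains some $b_i$, and \emph{free} otherwise. If $S$ has genus $g$ and $r$ marked circles, its \emph{weight} is
\[w(S)\coloneqq 2g+r-1.\]
The \emph{segment} of $b_i$ is the open interval in $\partial S$ running from $b_i$, in the positive direction, to the next marked point.

Arcs are taken up to isotopy fixing their endpoints. A \emph{system} is a finite set of arcs which are disjoint away from their endpoints and have connected complement. The arcs of a system ending at a point $x\in\partial S$ are linearly ordered: spread out their ends along $\partial S$ and use its orientation. They divide a neighbourhood of $x$ into \emph{corners}, which are ordered too, and which become boundary points when we cut. For a system $\xi$ let $S_\xi$ be the cut surface, marked by putting each $b_i$ in its \emph{first} corner. Accordingly, an end of an arc at $b_i$ is regarded as lying in the segment of $b_i$.

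\begin{lemma}\label{lem:cost}
Let $e$ be a non-separating arc in $S$. Then $w(S)-w(S_e)$ equals
\begin{enumerate}[(i)]
\item $0$, if $e$ joins a free circle to a different boundary circle;
\item $1$, if the ends of $e$ lie in the segments of two different marked points;
\item $2$, if the ends of $e$ lie in the same segment or in the same free circle.
\end{enumerate}
In the last case $S_e$ has a free circle running along one side of $e$.
\end{lemma}

\begin{proof}
If $e$ joins two different circles then cutting merges them and preserves the genus. Otherwise cutting lowers the genus by $1$ and splits a circle in two. Both halves are marked in case (ii), and at least one is free in case (iii).
\end{proof}

\begin{definition}
Let $W(S)$ be the simplicial complex whose simplices are the systems of arcs from $b_0$ to $\{b_1,b_2\}$ in which any two arcs ending at the same $b_i$ have the same order at $b_i$ as at $b_0$. We order the arcs of a simplex using $b_0$. Let $K(S)$ be the augmented chain complex of $W(S)$, graded by the \emph{number of arcs}, so that the empty system has degree $0$.
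\end{definition}

Cutting along the arcs of a simplex $\xi$ of $W(S)$ from last to first, Lemma \ref{lem:cost} (ii) gives
\begin{equation}\label{eq:costW}
w(S_\xi)=w(S)-|\xi|.
\end{equation}
The following is proved in Section \ref{sec:conn}.

\begin{theorem}\label{thm:conn}
For any marked surface and any coefficients, $H_j(K(S))=0$ for $2j<w(S)$.
\end{theorem}

\subsection{Triple covers}

Write $a=(01)$, $b=(02)$, $c=(12)$ for the transpositions of $\{0,1,2\}$. Let $u=x_1\cdots x_n$ be a word in these letters, of length $|u|=n$. Take three copies of $[0,n]\times[0,1]$ labelled $0,1,2$, slit them from each point $z_i=(i-\frac12,\frac12)$ straight up to the top edge, and reglue along the $i$th slit using $x_i$. This gives a branched triple cover $P_u$ of the rectangle. A braid on $n$ strands, considered as a mapping class of the rectangle, lifts to a unique mapping class $P_u\to P_{v}$ preserving the labels along the bottom edge, for a unique word $v$. Let $\cat{Hur}$ be the groupoid whose objects are the words, and whose morphisms $u\to v$ are the braids which lift in this way. It is monoidal under concatenation.

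Let $\cat{Surf}$ be the following groupoid. An object is a compact connected oriented surface $S$ with four disjoint parametrised intervals $I_0,I_1,I_2,J$ in its boundary, such that every boundary circle contains some $I_i$, and $J$ immediately precedes $I_0$. Morphisms are isotopy classes of orientation-preserving homeomorphisms respecting the intervals. Taking $b_i$ to be the midpoint of $I_i$ makes $S$ a marked surface with no free circles. Its isomorphism class is determined by its genus $g$ and by the permutation $\pi$ sending each marked point to the next one along $\partial S$. Its automorphism group is $\Gamma_{g,r(\pi)}$, where $r(\pi)$ is the number of cycles of $\pi$.

The groupoid $\cat{MCG}$ acts on $\cat{Surf}$ from the left, by boundary connected sum along $J$. The groupoid $\cat{Hur}$ acts from the right: to form $S\cdot u$, glue $I_i$ to the $i$th lift of the left edge of the rectangle in $P_u$, and take the $i$th lift of the right edge as the new $I_i$. These actions take place along disjoint intervals, so they commute. Replacing $\cat{Surf}$ by an equivalent groupoid, we may assume that they are strict and strictly commute.

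From now until the end of Section \ref{sec:gapproof}, $\bk$ is a field. Let $\gH$ and $\gM$ be the normalised $\bk$-chains on the nerves of $\cat{Hur}$ and $\cat{Surf}$. Then $\gH$ is a differential graded algebra and $\gM$ is an $(\gR,\gH)$-bimodule. They are graded by weight, where a word $u$ has weight $|u|$ and the genus $g$ part of $\gR$ has weight $2g$. For $\gH$-modules and the complexes built from them we index homology as $H_{w,d}$, by weight and degree. As a left $\gR$-module,
\begin{equation}\label{eq:M}
\gM\simeq\bigoplus_{\pi\in\mathfrak{S}_3}\gM^{r(\pi)},
\end{equation}
with the genus $g$ part of $\gM^r$ in weight $2g+r-1$.

Choose disjoint paths from the points $z_i$ to the right edge of the rectangle, the $i$th going down from $z_i$ and then passing below $z_{i+1},\ldots,z_n$. Let $\ell_i\subset P_u$ be the component of the preimage of the $i$th path which contains the ramification point. It is an arc joining the two sheets exchanged by $x_i$. The paths reach the right edge in the order $1,\ldots,n$ of the boundary orientation. So if $u$ is a word in $a$ and $b$ then, after dragging their ends to the marked points, $\ell_1<\cdots<\ell_n$ is a simplex of $W(S'\cdot u)$ for any $S'\in\cat{Surf}$, and cutting along it gives back $S'$. Define the \emph{type} of a simplex of $W(S)$ to be the word having a letter $a$ for each arc to $b_1$ and a letter $b$ for each arc to $b_2$, in order.

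\begin{lemma}\label{lem:destab}
Let $u$ be a word in $a$ and $b$, and $S\in\cat{Surf}$. Then $(S',f)\mapsto\{f(\ell_1),\ldots,f(\ell_n)\}$ is an equivalence from the groupoid of pairs $(S',f\colon S'\cdot u\to S)$ to the discrete set of simplices of $W(S)$ of type $u$.
\end{lemma}

\begin{proof}
A simplex $\xi$ of type $u$ is the image of the pair given by $S_\xi$ and the regluing map. If two pairs have the same image then by isotopy extension we may assume that the two maps agree near the arcs, and cutting gives an isomorphism of pairs. Finally $\Aut(S')\to\Aut(S'\cdot u)$ is injective, because spaces of arcs have contractible components \cite[Th\'eor\`eme 5]{Gramain}; compare \cite[Lemma 3.1]{GKRW}.
\end{proof}

\subsection{Twisted tensor products}

For $A\subset\{1,\ldots,n\}$ let $s_A$ be the braid which moves the points $z_i$ with $i\in A$ to the left of all the others, passing above them, and preserves the order within both groups. It is a morphism $u\to u_A'u_A''$ in $\cat{Hur}$. Here $u''_A$ is the subword of $u$ on the complement of $A$, and $u'_A$ consists of the letters $x_i$ for $i\in A$, each conjugated by the ordered product of the $x_j$ with $j<i$ and $j\notin A$.

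Let $T=\bk\langle a,b,c\rangle$ be the free algebra, with its length $n$ part $T(n)$ placed in weight $n$ and degree $n$, and set
\begin{equation}\label{eq:coproduct}
\Delta(u)=\sum_A\operatorname{sgn}(s_A)\,u'_A\otimes u''_A.
\end{equation}
This is coassociative already at the level of braids: both iterated coproducts are sums over ordered partitions $(A_1,A_2,A_3)$, using the braid in which $A_1$ passes above $A_2$ and both pass above $A_3$. We abbreviate it to $\Delta(u)=\sum u'\otimes u''$. Let ${}^uv$ be the word obtained by conjugating every letter of $v$ by the product of the letters of $u$. Then
\begin{equation}\label{eq:mult}
\Delta(uv)=\sum(-1)^{|u''||v'|}\,u'\cdot{}^{u''}v'\otimes u''v''.
\end{equation}
The subalgebra $U\coloneqq\bk\langle a,b\rangle$ satisfies $\Delta(U)\subset T\otimes U$, so it is a left $T$-comodule.

A \emph{twisting cochain} is a weight-preserving map $\vartheta\colon T\to\gH$ of degree $-1$ with $\vartheta(1)=0$ and
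\begin{equation}\label{eq:MC}
d\vartheta(u)=\sum(-1)^{|u'|}\vartheta(u')\vartheta(u'').
\end{equation}
Given one, a right $\gH$-module $X$, and a graded left $T$-comodule $V$, we write $X\tw V$ for $X\otimes V$ with the differential
\[d(m\otimes v)=dm\otimes v+(-1)^{|m|}\sum m\,\vartheta(v')\otimes v''.\]
It is an exact functor of $V$.

\begin{proposition}\label{prop:koszul}
There is a twisting cochain $\vartheta$ such that $H_{w,d}(\gM\tw U)=0$ for $2d<w$.
\end{proposition}

\begin{proof}
We work with functors from $\cat{Hur}$ and from $\cat{Surf}$ to chain complexes. Under Day convolution the former are a monoidal category acting on the latter, and taking colimits turns convolution into tensor product. Let $\widetilde{\gH}(u)$ and $\widetilde{\gM}(S)$ be the chains on the contractible groupoids $\cat{Hur}/u$ and $\cat{Surf}/S$. These are projective resolutions of the constant functors $\underline{\bk}$. They form an algebra and a right module, with colimits $\gH$ and $\gM$.

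Let $\widetilde T$ be the sum over all words $u$ of the representable functors $\bk[\cat{Hur}(u,-)]$, with generator $[u]$ in degree $|u|$. Using the braids $s_A$, formula \eqref{eq:coproduct} makes $\widetilde T$ a coalgebra with colimit $T$. The words in $a$ and $b$ give a subcomodule $\widetilde U$ with colimit $U$.

We construct a twisting cochain $\widetilde T\to\widetilde{\gH}$, which amounts to chains $\vartheta[u]\in\widetilde{\gH}(u)$ of degree $|u|-1$, by induction on $|u|$. For a letter $x$ let $\vartheta[x]$ be the vertex $\mathrm{id}_x$. For $|u|\geq2$ the right side of \eqref{eq:MC} is a cycle in $\widetilde{\gH}(u)$, by coassociativity. When $|u|=2$ it has augmentation zero, as its two terms have opposite signs. It is therefore a boundary, and we choose $\vartheta[u]$ to bound it. Taking colimits gives $\vartheta\colon T\to\gH$.

Now $\widetilde{\gM}\tw\widetilde U$ is a non-negatively graded complex of projective functors, with colimit $\gM\tw U$. Evaluate it at $S$ and filter by word length. The graded piece belonging to $u$ is the chain complex of the groupoid in Lemma \ref{lem:destab}, shifted by $|u|$. By that lemma the augmentation
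\[(\widetilde{\gM}\tw\widetilde U)(S)\lra(\underline{\bk}\tw\widetilde U)(S)\]
is a quasi-isomorphism, and its target has a basis given by the simplices of $W(S)$. In the target only the subsets $A=\{i\}$ contribute to the differential, with signs $(-1)^{i-1}$. The braid $s_{\{i\}}$ moves $z_i$ to the far left without crossing the paths of the other branch points, so the corresponding term forgets the arc $\ell_i$ and keeps the others. The target is thus $K(S)$.

It follows that the weight $w$ part of $\gM\tw U$ is the sum, over isomorphism classes of $S$ of weight $w$, of the homotopy orbits of $\Aut(S)$ on $K(S)$. Now apply Theorem \ref{thm:conn}.
\end{proof}

We fix such a $\vartheta$.

\section{The arc complex is highly acyclic}\label{sec:conn}

For disjoint non-empty finite sets $\Delta_0,\Delta_1\subset\partial S$, let $B_0(S,\Delta_0,\Delta_1)$ be the simplicial complex of all systems of arcs from $\Delta_0$ to $\Delta_1$. We use the following theorem of Harer \cite{Harer}, in the form proved in \cite[Theorem 4.8]{Wahl}.

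\begin{theorem}\label{thm:harer}
If $S$ has genus $g$ and $\Delta_0\cup\Delta_1$ meets $r'$ boundary circles, then $B_0(S,\Delta_0,\Delta_1)$ is $(2g+r'-3)$-connected. In particular its augmented chain complex, graded by the number of arcs, has no homology in degrees less than $2g+r'-1$.
\end{theorem}

For any system $\eta$, we identify $W(S_\eta)$ with the subcomplex of $W(S)$ of those $\xi$ such that $\xi\sqcup\eta$ is a system in which $\xi$ precedes $\eta$ at every marked point. Cutting can create free circles, which costs weight. The second part of the following statement recovers just enough of that loss for an induction to work. The first part is Theorem \ref{thm:conn}.

\begin{theorem}\label{thm:technical}
Let $S$ be a marked surface.
\begin{enumerate}[(i)]
\item $H_j(K(S))=0$ for $2j<w(S)$.
\item Let $p$ be a point on a free circle and $x$ be a marked point. Then the map
\begin{equation}\label{eq:onto}
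\bigoplus_eH_j(K(S_e))\lra H_j(K(S)),
\end{equation}
where $e$ runs over the non-separating arcs from $p$ to $x$, is onto for $2j\leq w(S)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $w=w(S)$. If $S$ has genus $0$ then no system contains two arcs with the same endpoints. Hence $W(S)=B_0(S,\{b_0\},\{b_1,b_2\})$, and $H_j(K(S))=0$ for $j<w$ by Theorem \ref{thm:harer}. This leaves only (ii) with $j=0$, which holds because an arc $e$ exists. We may therefore assume that $S$ has positive genus, and argue by induction on the rank of $H_1(S)$. Thus both statements hold for $S_\eta$ whenever $\eta$ is a non-empty system.

We treat the two statements together, making the following choices.
\begin{itemize}
\item In case (i), let $p$ be a point in the segment of $b_1$, and put $x=b_0$, $y=b_2$ and $w_1=w-1$.
\item In case (ii), choose $y$ so that $\{x,y\}$ is $\{b_0,b_1\}$ or $\{b_0,b_2\}$, and put $w_1=w$.
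\end{itemize}
In both cases $p$ is not in the segment of $y$, and $w(S_e)=w_1$ for each non-separating arc $e$ from $p$ to $x$. We shall show that \eqref{eq:onto} is onto for $2j\leq w_1$. In case (ii) this is the claim. In case (i), sliding the end of $e$ back from $p$ to $b_1$ gives a vertex of $W(S)$ which comes after every simplex of $W(S_e)$ at both of its ends. So $W(S_e)$ lies in the star of that vertex and \eqref{eq:onto} is zero, and the claim follows here too.

Let $\mathcal{A}$ be the simplicial complex of systems $\xi\sqcup\eta$, where $\xi$ is a simplex of $W(S)$ and $\eta$ consists of arcs from $p$ to $x$ (either may be empty), subject to the following condition:
\begin{quote}
every arc of $\xi$ with an end at $x$ precedes all of $\eta$ there, except that the last arc of $\xi$ is unconstrained if it joins $x$ and $y$.
\end{quote}
This condition is inherited by subsets. Let $A$ be the augmented chain complex of $\mathcal{A}$, graded by the number of arcs. Fix $j$ with $2j\leq w_1$.

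\vspace{1ex}
\noindent\textbf{Claim 1}: $H_j(A)=0$.

Filter $A$ by $|\xi|$. The graded piece belonging to $\xi$ is the augmented chain complex of $B_0(S_\xi,\{p\},\Delta)$ shifted by $|\xi|$, where $\Delta$ consists of the last corner at $x$ or of the last two. Suppose that $S_\xi$ has genus $h$ and $r$ marked circles, and that $\{p\}\cup\Delta$ meets $r'$ circles. Put $n=|\xi|+2h$. Then $n\geq1$ since $S$ has positive genus, and $w=n+r-1$ by \eqref{eq:costW}. By Theorem \ref{thm:harer} it is enough to check that
\[2(n+r'-1)>w_1.\]
If $r'\geq2$ this holds because $w_1\leq n+2$. In case (ii) we do have $r'\geq2$, as $\xi$ does not touch the circle containing $p$. In case (i), following $\partial S_\xi$ forwards from $p$ and from the last corner at $b_0$ leads to two different marked points. So either $r'\geq2$, or else $r\leq2$ and $w_1\leq n<2n$. This proves Claim 1.

\vspace{1ex}

Next filter $A$ by $|\eta|$, as $K(S)=A_0\subset A_1\subset\cdots$. The graded piece belonging to a system $\eta$ with $m\geq1$ arcs is the $m$-fold shift of a complex $L_\eta$. Separating those $\xi$ which make use of the exception, we find that $L_\eta$ is the mapping cone of the map
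\begin{equation}\label{eq:cone}
\bigoplus_\rho K(S_{\eta\sqcup\rho})\lra K(S_\eta)
\end{equation}
given by the inclusions. Here $\rho$ runs over the non-separating arcs in $S_\eta$ from $y$ to a corner at $x$ other than the first. By Lemma \ref{lem:cost},
\begin{equation}\label{eq:costeta}
w(S_\eta)\geq w_1-2(m-1).
\end{equation}
No arc of $\eta$ has an end in the segment of $y$. That segment is therefore unchanged in $S_\eta$ and contains no corner at $x$, so Lemma \ref{lem:cost} gives $w(S_{\eta\sqcup\rho})\geq w(S_\eta)-1>2(j-m)$. By (i) for $S_{\eta\sqcup\rho}$, the source of \eqref{eq:cone} has no homology in degree $j-m$. Thus
\begin{equation}\label{eq:coker}
H_{j+1-m}(L_\eta)=\operatorname{coker}\Big(\bigoplus_\rho H_{j+1-m}(K(S_{\eta\sqcup\rho}))\to H_{j+1-m}(K(S_\eta))\Big).
\end{equation}

\vspace{1ex}
\noindent\textbf{Claim 2}: If $m\geq2$ then $H_{j+1-m}(L_\eta)=0$.

We have $2(j+1-m)\leq w_1-2(m-1)$. If \eqref{eq:costeta} is strict, then $H_{j+1-m}(K(S_\eta))=0$ by (i) for $S_\eta$. If it is an equality, then on cutting the arcs of $\eta$ one at a time the final cut lowers the weight by $2$. By Lemma \ref{lem:cost} some free circle of $S_\eta$ runs along an arc of $\eta$, and so contains a corner $p'$ at $x$. This is not the first corner, which is marked. All arcs from $p'$ to $y$ therefore occur among the $\rho$, and \eqref{eq:coker} vanishes by (ii) applied to $S_\eta$, $p'$ and $y$. This proves Claim 2.

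\vspace{1ex}

By Claim 2 we have $H_{j+1}(A/A_1)=0$. Together with \eqref{eq:coker} for $m=1$ and Claim 1, this shows that each of the maps
\[\bigoplus_eH_j(K(S_e))\lra H_{j+1}(A_1/A_0)\lra H_{j+1}(A/A_0)\overset{\partial}\lra H_j(A_0)\]
is onto. Up to sign their composition is \eqref{eq:onto}.
\end{proof}

\section{Secondary homological stability}\label{sec:stability}

\subsection{The Fomin--Kirillov algebra}

The graded dual $T^*$ of the coalgebra $T$ is an algebra, graded by length. It acts on $T$ from the left by $e\cdot t=\sum t'\,e(t'')$. By coassociativity this action is by maps of left $T$-comodules. Let $\alpha,\beta,\gamma\in T^*$ be dual to $a,b,c$, and let $E\subset T^*$ be the subalgebra they generate. If $x^*$ is dual to a letter $x$, then \eqref{eq:mult} gives
\begin{equation}\label{eq:leibniz}
x^*\cdot(uv)=u\,(x^*\cdot v)+(-1)^{|v|}(x^*\cdot u)\,{}^xv.
\end{equation}

\begin{lemma}\label{lem:E}\mbox{}
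\begin{enumerate}[(i)]
\item The subalgebra $N$ generated by $\alpha$ and $\beta$ has basis $1,\alpha,\beta,\alpha\beta,\beta\alpha,\alpha\beta\alpha=\beta\alpha\beta$, and $E$ is a free left $N$-module on $1$ and $\gamma$.
\item The left socle of $E$ is spanned by $\omega=\alpha\beta\alpha\gamma$, and $E\cong\Hom_\bk(E,\bk)$ as left modules, up to a shift.
\item $\Tor^E_i(\bk,\bk)$ is concentrated in lengths $m$ with $i\leq m\leq\frac32i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The component of $\Delta(xy)$ in $T(1)\otimes T(1)$ is $x\otimes y-xyx^{-1}\otimes x$. The map $(x,y)\mapsto(xyx^{-1},x)$ fixes each pair $(x,x)$ and permutes the pairs with any given product. Hence
\[\alpha^2=\beta^2=\gamma^2=0,\qquad\gamma\alpha=-\alpha\beta-\beta\gamma,\qquad\gamma\beta=-\beta\alpha-\alpha\gamma.\]
Expanding $0=\gamma\alpha^2$ gives $\alpha\beta\alpha=\beta\alpha\beta$. So the six listed monomials span $N$, and $E=N+N\gamma$. Suppose there were a non-trivial homogeneous relation among the resulting twelve monomials. Multiplying on the right by $\gamma$ if necessary, and then on the left by a monomial in $\alpha$ and $\beta$, we would obtain $\omega=0$. But by \eqref{eq:leibniz}
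\[abac\overset{\gamma}\longmapsto aba\overset{\alpha}\longmapsto ab+ca\overset{\beta}\longmapsto a\overset{\alpha}\longmapsto1.\]

(ii) By (i), the elements killed on the left by $\alpha$ and $\beta$ are spanned by $\alpha\beta\alpha$ and $\omega$. The relations give $\gamma\alpha\beta\alpha=-\omega$, so the socle is $\bk\omega$. Thus $E$ embeds in the injective hull $\Hom_\bk(E,\bk)$ of $\bk$, which has the same dimension.

(iii) The lower bound holds for any connected graded algebra. For the upper bound let $t_i(N)$ and $t_i(E)$ be the largest lengths occurring in $\Tor_i(\bk,\bk)$ over these algebras, and let $[m]$ raise length by $m$. There is an exact sequence of right $N$-modules
\[0\lra\bk[3]\lra\alpha N\oplus\beta N\lra N\lra\bk\lra0.\]
Left multiplication by $\alpha$ gives a free resolution $\cdots\to N[2]\to N[1]\to\alpha N$, and similarly for $\beta$. Hence $t_0(N)=0$, $t_1(N)=1$, and $t_i(N)\leq\max(i,t_{i-2}(N)+3)$, so that $t_i(N)\leq\frac32i$. By (i) there is an exact sequence $0\to\bk[1]\to\bk\otimes_NE\to\bk\to0$, and $\Tor^E(\bk\otimes_NE,\bk)=\Tor^N(\bk,\bk)$. Therefore $t_i(E)\leq\max(t_i(N),t_{i-1}(E)+1)$, and the bound follows by induction.
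\end{proof}

Let $I\subset T$ be the joint kernel of $\alpha$, $\beta$ and $\gamma$. It is a subcomodule, with $I(0)=\bk$ and $I(1)=0$. The next two lemmas are versions of the usual freeness theorem for Hopf modules.

\begin{lemma}\label{lem:free}
$T$ is a free graded $E$-module.
\end{lemma}

\begin{proof}
Let $F_m\subset T$ be the subspace killed by all elements of $E$ of length greater than $m$, so that $F_{-1}=0$ and $F_4=T$. The action gives an injection $F_m/F_{m-1}\to\Hom_\bk(E(m),I)$. For $v\in I$, formula \eqref{eq:leibniz} gives $e\cdot(vt)=v(e\cdot t)$. So if $t\in T(m)$ then $vt$ lies in $F_m$ and is sent to $e\mapsto e(t)v$. As $E(m)\subset T(m)^*$, these maps span $\Hom_\bk(E(m),I)$.

Choose a graded projection $\mathrm{pr}\colon T\to I$. We have shown that the $E$-linear map $T\to\Hom_\bk(E,I)$ given by $t\mapsto(e\mapsto\mathrm{pr}(e\cdot t))$ is an isomorphism on associated gradeds, hence an isomorphism. Its target is free by Lemma \ref{lem:E} (ii).
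\end{proof}

\begin{lemma}\label{lem:filt}
Let $V$ be $T$ or $\ker(\gamma\colon T\to T)$. Then $V$ has an exhaustive filtration by subcomodules whose $m$th quotient is a sum of copies of $U[m]$, for $m\geq0$.
\end{lemma}

\begin{proof}
In both cases $UV\subset V$, using \eqref{eq:leibniz} in the second. Let $V_m$ be the left $U$-submodule generated by the elements of $V$ of length at most $m$. It is a subcomodule by \eqref{eq:mult}. Choose a complement $Q$ to $V_{m-1}(m)$ in $V(m)$. For $u\in U$ and $q\in Q$ we have $\Delta(uq)\equiv\sum u'\otimes u''q$ modulo $T\otimes V_{m-1}$. So multiplication is a surjection of comodules $U\otimes Q\to V_m/V_{m-1}$, with trivial coaction on $Q$. An element of least length in its kernel has trivial coaction, and applying the counit to the factor $U$ shows that it lies in $1\otimes Q$. The map is injective there, so the kernel is zero.
\end{proof}

\subsection{A vanishing criterion}

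\begin{proposition}\label{prop:criterion}
Let $X$ be a right $\gH$-module concentrated in non-negative weights. Suppose that
\begin{enumerate}[(a)]
\item $H_{w,d}(X\tw U)=0$ for $2d<w$, and
\item there are $s>\frac13$ and $C$ such that $H_{w,d}(X)=0$ for $d<sw-C$.
\end{enumerate}
Then $H_{w,d}(X)=0$ for $2d\leq w-4$.
\end{proposition}

\begin{proof}
We may assume $s\leq1$. All filtrations below are finite in each weight. Put
\[Z=X\tw T,\qquad Z'=X\tw\ker(\gamma),\qquad Y=X\tw I.\]
Replacing a comodule $V$ by $V[m]$ shifts $X\tw V$ by $(m,m)$. So (a) and Lemma \ref{lem:filt} give
\begin{equation}\label{eq:Z}
H_{w,d}(Z)=0=H_{w,d}(Z')\quad\text{for }2d<w.
\end{equation}

The algebra $E$ acts on $Z$ through $T$, commuting with the differential, and an element of length $m$ acts with bidegree $(-m,-m)$. By Lemma \ref{lem:free} the underlying $E$-module of $Z$ is free. Write $Z_E=\bk\otimes_EZ$ for the underived coinvariants. By Lemma \ref{lem:E} (ii), $\omega$ induces an isomorphism $Z_E\to Y$, so
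\begin{equation}\label{eq:norm}
H_{w,d}(Z_E)\cong H_{w-4,d-4}(Y).
\end{equation}
Filtering $I$ by length filters $Y$ by one copy of $X$, which is a subcomplex, followed by copies of $X$ shifted by $(m,m)$ with $m\geq2$. Hence $Y$ and $Z_E$ satisfy (b), for a larger constant $C$.

\vspace{1ex}
\noindent\textbf{Claim}: $H_{w,d}(Z)\to H_{w,d}(Z_E)$ is onto for $2d\leq w$.

Take a minimal free resolution of the right $E$-module $\Omega_0=\bk$, broken into short exact sequences $0\to\Omega_{i+1}\to G_i\to\Omega_i\to0$. These remain exact after applying $-\otimes_EZ$. It is enough to show that $H_{w,d-1}(\Omega_1\otimes_EZ)=0$.

For $i\geq1$, the group $H_{w,d-i}(G_i\otimes_EZ)$ is a sum of groups $H_{w+m,d-i+m}(Z)$ with $m\leq\frac32i<2i$, by Lemma \ref{lem:E} (iii). These vanish by \eqref{eq:Z}. The connecting homomorphisms therefore give injections
\[H_{w,d-1}(\Omega_1\otimes_EZ)\hookrightarrow H_{w,d-2}(\Omega_2\otimes_EZ)\hookrightarrow\cdots.\]
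The module $\Omega_i$ is a quotient of $G_i$, so it has a finite composition series with factors $\bk[m]$ for $i\leq m\leq\frac32i+4$. Thus $H_{w,d-i}(\Omega_i\otimes_EZ)$ vanishes if the groups $H_{w+m,d-i+m}(Z_E)$ do for all such $m$. We have $d-i+m\leq d+\frac{m+8}{3}$. As $s>\frac13$ and $m\geq i$, this is less than $s(w+m)-C$ once $i$ is large. This proves the claim.

\vspace{1ex}

If $\gamma\cdot t=0$ then $t=\gamma\cdot(tc)$ by \eqref{eq:leibniz}. So the image of $\gamma$ on $T$ equals its kernel, and $\gamma$ induces an isomorphism $Z/\gamma Z\to Z'$. By \eqref{eq:Z},
\[H_{w,d}(Z/\gamma Z)\cong H_{w-1,d-1}(Z')=0\quad\text{for }2d\leq w.\]
The map in the claim factors through this group. Hence $H_{w,d}(Z_E)=0$ for $2d\leq w$, and \eqref{eq:norm} gives $H_{w,d}(Y)=0$ for $2d\leq w-4$.

Finally, let $2d\leq w-4$ and use induction on $w$. For $m\geq2$ we have $2(d+1-m)\leq(w-m)-4$, so $H_{w-m,d+1-m}(X)=0$. The filtration of $Y$ then shows that $H_{w,d+1}(Y/X)=0$. Therefore $H_{w,d}(X)$ injects into $H_{w,d}(Y)=0$.
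\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}\label{sec:gapproof}

We may assume that $s\leq1$, and that $\gN$ is a right module built from cells of bidegrees $(g,d)$ with $d\geq g$. Give its genus $g$ part weight $2g$, and consider the right $\gH$-module $X=\gN\otimes_\gR\gM$.

The cells of $\gN$ filter $X\tw U=\gN\otimes_\gR(\gM\tw U)$ by copies of $\gM\tw U$ shifted in weight by $2g$ and in degree by at least $g$. So hypothesis (a) of Proposition \ref{prop:criterion} follows from Proposition \ref{prop:koszul}.

By Theorem \ref{thm:input} (ii), $\gN\otimes_\gR\gM^r$ is filtered, up to equivalence, by sums of complexes $S^{g',d'}\otimes\gN$ with $d'\geq g'$. Its homology therefore vanishes in genus $g$ and degrees $d<sg-C$. By \eqref{eq:M} and $w\leq2g+2$, hypothesis (b) holds with slope $\frac s2>\frac13$.

Thus $H_{w,d}(X)=0$ for $2d\leq w-4$. On the summand $\gN\otimes_\gR\gM^3$ we have $w=2g+2$, so its homology vanishes for $d\leq g-1$. Removing two discs and filling them back in exhibits $\gR$ as a retract of the left module $\gM^3$. So $\gN$ is a retract of $\gN\otimes_\gR\gM^3$, which finishes the proof. \qed

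\subsection{Consequences}

\begin{corollary}\label{cor:modules}
Let $\gN$ be a left $\gR_\bZ$-module with $H_{g,d}(\bZ\otimes_{\gR_\bZ}\gN)=0$ for $d<g-n$. Then $\varphi_*\colon H_{g-3,d-2}(\gN/\sigma)\to H_{g,d}(\gN/\sigma)$ is an epimorphism for $d\leq g-n-1$ and an isomorphism for $d\leq g-n-2$.
\end{corollary}

\begin{proof}
Filter the cofibre $\gC_\varphi\otimes_{\gR_\bZ}\gN$ by the cells of $\gN$, and use \eqref{eq:main}.
\end{proof}

The hypothesis holds with $n=0$ for mapping class groups of surfaces with any fixed numbers of punctures and additional boundary circles \cite[Theorem 5.15]{GKRW}. It also holds for the homology of $\Gamma_{g,1}$ with coefficients in $H_1(\Sigma_{g,1};\bZ)^{\otimes n}$ \cite[Section 5.5.1]{GKRW}.

\begin{proof}[Proof of Corollary \ref{cor:C}]
By \cite[Lemma 3.6]{GKRW} we have $H_1(\Gamma_{1,1},\Gamma_{0,1};\bZ)\cong\bZ$ and $H_2(\Gamma_{2,1},\Gamma_{1,1};\bQ)\cong\bQ$. By Theorem \ref{thm:A} these surject onto the groups in (i) and (ii) respectively, and the group in (iii) surjects onto $H_8(\Gamma_{10,1},\Gamma_{9,1};\bQ)$. This last group and those in (ii) are non-zero by \cite[Theorem B (iv), (v)]{GKRW}.

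For (iv) write $\gR=\gR_\bZ$. The group in question is $H_{g,g}(\bZ\otimes_\gR\bZ)$, by \cite[Section 3]{GKRW}. Let $\mathbf{F}$ be the fibre of the projection $\gC_\varphi\to\bZ$ to genus $0$. By \eqref{eq:main} it has no homology for $d<g$. Filtering $\mathbf{F}$ by genus gives trivial modules, so by Theorem \ref{thm:input} (iii) the same holds for $\bZ\otimes_\gR\mathbf{F}$. Hence $H_{g,g}(\bZ\otimes_\gR\gC_\varphi)\to H_{g,g}(\bZ\otimes_\gR\bZ)$ is onto. By \eqref{eq:cells} its source vanishes for $g\geq5$.
\end{proof}

\section{Witten's class and optimality}\label{sec:optimal}

In this section $\bk=\bQ$. We construct a self-map of $\gR/\sigma$ of slope $1$, and show that its iterates give non-zero classes in $\gC_\varphi$.

\subsection{A self-map of slope one}

Let $\tau\in H_1(\Gamma_{1,1};\bQ)$ be the class of a non-separating Dehn twist. As $H_1(\Gamma_{2,1};\bQ)=0$, there is a class $t\in H_{2,2}(\gR/\sigma)$ with $\partial t=\tau$.

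\begin{lemma}\label{lem:theta}
There is a map of left $\gR$-modules $\theta\colon S^{2,2}\otimes\gR/\sigma\to\gR/\sigma$ with $\theta_*(1)=t$.
\end{lemma}

\begin{proof}
The obstruction is $\sigma\cdot t$. Because $\gR$ is an $E_2$-algebra, left multiplication by $\sigma$ on $\gR/\sigma$ is homotopic to a module map \cite[Section 12.2]{Ek}. Every module map $S^{1,0}\otimes\gR/\sigma\to\gR/\sigma$ is null, since $H_{1,0}(\gR/\sigma)=0=H_{2,1}(\gR/\sigma)$. So $\sigma\cdot t=0$.
\end{proof}

\subsection{A module from the \texorpdfstring{$4$}{4}-spin theory}

Let $\Mbar_{g,n}$ be the moduli space of stable curves. Gluing the second marked point of one curve to the first marked point of another makes $\bigsqcup_{g\geq1}\Mbar_{g,2}$ a semigroup, and
\[\gP\coloneqq\bQ\oplus\bigoplus_{g\geq1}H_*(\Mbar_{g,2};\bQ)\]
an algebra. Guill\'en Santos, Navarro, Pascual and Roig \cite{GNPR} proved that the modular operad of rational chains on the spaces $\Mbar_{g,n}$ is formal. In particular the chains on this semigroup, with a unit adjoined, are joined to $\gP$ by quasi-isomorphisms of algebras. We may take these to induce the identity on homology.

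Let $\mathcal{N}_g\to\Mbar_{g,2}$ be the space of stable curves equipped with a tangent ray at each marked point, and a ray in the tensor product of the two tangent lines at each node \cite{KSV}. It is a torus bundle over the real oriented blow-up of $\Mbar_{g,2}$ along the boundary, and is a model for $B\Gamma_{g,2}$. Gluing lifts to these spaces, where on fundamental groupoids it is the composition of cobordisms. Identifying two opposite sides of the rectangular boundary of $\Sigma_{g,1}$ gives $\Sigma_{g,2}$, and turns boundary connected sum into this composition. As the spaces are aspherical, we obtain maps
\[\gR\lra\bQ\oplus\bigoplus_{g\geq1}C_*(\mathcal{N}_g)\lra\bQ\oplus\bigoplus_{g\geq1}C_*(\Mbar_{g,2})\simeq\gP\]
in the homotopy category of differential graded algebras.

We recall the properties of Witten's $4$-spin classes from \cite[Sections 0.2 and 0.3]{PPZ}. For $a_i\in\{0,1,2\}$ there is a class $\mathsf{W}_g(a_1,\ldots,a_n)\in H^*(\Mbar_{g,n};\bQ)$ of cohomological degree $g-1+\frac12\sum a_i$, which is zero unless this number is an even integer. Its pullback along a gluing map is the sum over $a$ of the classes having insertions $a$ and $2-a$ at the two branches of the node. Inserting $0$ at a new point is the same as pulling back along the forgetful map. Finally, $\mathsf{W}_0(a_1,a_2,a_3)$ is $1$ if $a_1+a_2+a_3=2$ and $0$ otherwise, and $\mathsf{W}_0(1,1,2,2)$ integrates to $\frac14$.

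Let $\gL$ have basis $\{v_g\}_{g\geq0}$. Put $a_g=0$ for even $g$ and $a_g=2$ for odd $g$, and give $v_g$ the bidegree $(g,g-\frac12a_g)$. For $z\in H_*(\Mbar_{h,2};\bQ)$ set
\[v_g\cdot z=\langle\mathsf{W}_h(a_g,2-a_{g+h}),z\rangle\,v_{g+h}.\]
The degree formula shows that this respects bidegrees, and that $\mathsf{W}_h(a_g,2-a)=0$ unless $a=a_{g+h}$. So the gluing property makes $\gL$ a right $\gP$-module with zero differential. It vanishes in bidegrees $(g,d)$ with $d>g$, and $v_g\mapsto v_{g+2}$ is a module endomorphism.

For a left $\gR$-module $\gN$ write $\gL\otimes_\gR\gN$ for $\gL\otimes_\gP(\gP\otimes_\gR\gN)$. The class $v_0$ gives a natural map $\gN\to\gL\otimes_\gR\gN$.

\begin{lemma}\label{lem:detect}
The image of $t$ in $H_{2,2}(\gL\otimes_\gR\gR/\sigma)$ is $\nu\cdot(v_2\otimes1)$ for some $\nu\neq0$.
\end{lemma}

\begin{proof}
Let $D$ be a small holomorphic disc in the stack $\Mbar_{1,2}$, meeting the boundary transversely at a single general point of the divisor $\delta_\irr$ of irreducible nodal curves. Choose tangent rays at the marked points continuously over $D$. Suitably oriented, $\partial D$ is a loop in $\mathcal{N}_1$ representing the image of $\tau$. Gluing on a fixed smooth curve of genus $1$, representing $\sigma$, turns $D$ into a disc $D'$ in $\Mbar_{2,2}$. The image of $t$ in $H_2(\mathcal{N}_2,\mathcal{N}_1;\bQ)$ is represented by a rational chain $B$ in $\mathcal{N}_2$ with boundary $\partial D'$. So its image in $H_2(\Mbar_{2,2},\Mbar_{1,2};\bQ)$ comes from the cycle $z=B-D'$. If $f\colon\Mbar_{2,2}\to\Mbar_{2,1}$ forgets the first point, then the image of $t$ has the stated form with
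\[\nu=\langle\mathsf{W}_2(0,2),z\rangle=\langle f^*\mathsf{W}_2(2),z\rangle.\]

The group $H^2(\Mbar_{2,1};\bQ)$ is spanned by the cotangent class $\psi$ and the two boundary classes $\delta_\irr$ and $\delta_1$ \cite[Theorem 2.2]{AC}. Write $\mathsf{W}_2(2)=c_\psi\psi+c_\irr\delta_\irr+c_1\delta_1$. Over $\mathcal{N}_2$ the rays trivialise the cotangent lines and the line bundle of each boundary divisor. All these trivialisations extend over $D'$ except the one for $\delta_\irr$, where the obstruction is $\pm1$. The classes $f^*\psi$ and $f^*\delta_1$ are combinations of a cotangent class and of boundary divisors other than $\delta_\irr$, while $f^*\delta_\irr=\delta_\irr$. Hence $\nu=\pm c_\irr$.

Suppose that $c_\irr=0$. Consider first the family obtained by attaching a varying curve in $\Mbar_{1,1}$ to a fixed smooth two-pointed curve of genus $1$. On it $\psi$ has degree zero and $\delta_1$ does not. The class $\mathsf{W}_2(2)$ has degree zero on it, because no $\mathsf{W}_1(a)$ has cohomological degree $2$. Thus $c_1=0$, and $\mathsf{W}_2(2)=c_\psi\psi$.

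Now take the family over $\Mbar_{0,4}$ obtained by gluing two of the four points to each other, and the other two to two of the points of a three-pointed rational curve. On it $\psi$ again has degree zero. But $\mathsf{W}_2(2)$ restricts to
\[\sum_{i,j,k}\mathsf{W}_0(2,i,j)\,\mathsf{W}_0(2-i,2-j,k,2-k)=\mathsf{W}_0(2,2,1,1)\neq0.\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The self-map $\gL\otimes_\gR\theta$ commutes with the endomorphism $v_g\mapsto v_{g+2}$. By Lemmas \ref{lem:theta} and \ref{lem:detect} it therefore sends the class of $v_{2i}\otimes1$ to that of $\nu\cdot v_{2i+2}\otimes1$. So $\theta_*^k(1)\in H_{2k,2k}(\gR/\sigma)$ maps to $\nu^k\cdot v_{2k}\otimes1$ in $H_{2k,2k}(\gL\otimes_\gR\gC_\varphi)$.

By \eqref{eq:cells}, the complex $\gL\otimes_\gR\gC_\varphi$ has a model consisting of four copies of $\gL$ shifted along the diagonal. This model is zero in bidegrees $(g,d)$ with $d>g$, so the non-zero cycle $v_{2k}\otimes1$ is not a boundary. Thus $\theta_*^k(1)$ has non-zero image in the rational homology of $\gC_\varphi$, which means that it is not in the image of $\varphi_*\otimes\bQ$.
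\end{proof}

\begin{thebibliography}{GKRW19}

\bibitem[AC98]{AC}
E.~Arbarello and M.~Cornalba, \emph{Calculating cohomology groups of moduli spaces of curves via algebraic geometry}, Publ. Math. IH\'ES \textbf{88} (1998).

\bibitem[Bol12]{Boldsen}
S.~K. Boldsen, \emph{Improved homological stability for the mapping class group with integral or twisted coefficients}, Math. Z. \textbf{270} (2012).

\bibitem[ETW17]{ETW}
J.~S. Ellenberg, T.~Tran, and C.~Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.

\bibitem[EVW16]{EVW}
J.~S. Ellenberg, A.~Venkatesh, and C.~Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. \textbf{183} (2016).

\bibitem[FK99]{FK}
S.~Fomin and A.~N. Kirillov, \emph{Quadratic algebras, Dunkl elements, and Schubert calculus}, Advances in geometry, Progr. Math. \textbf{172}, Birkh\"auser, 1999.

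\bibitem[GKRW18]{Ek}
S.~Galatius, A.~Kupers, and O.~Randal-Williams, \emph{Cellular $E_k$-algebras}, arXiv:1805.07184.

\bibitem[GKRW19]{GKRW}
S.~Galatius, A.~Kupers, and O.~Randal-Williams, \emph{$E_2$-cells and mapping class groups}, Publ. Math. IH\'ES \textbf{130} (2019), arXiv:1805.07187.

\bibitem[GNPR05]{GNPR}
F.~Guill\'en Santos, V.~Navarro, P.~Pascual, and A.~Roig, \emph{Moduli spaces and formal operads}, Duke Math. J. \textbf{129} (2005), arXiv:math/0402098.

\bibitem[Gra73]{Gramain}
A.~Gramain, \emph{Le type d'homotopie du groupe des diff\'eomorphismes d'une surface compacte}, Ann. Sci. \'Ecole Norm. Sup. \textbf{6} (1973).

\bibitem[Har85]{Harer}
J.~L. Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. \textbf{121} (1985).

\bibitem[HVW22]{HVW}
O.~Harr, M.~Vistrup, and N.~Wahl, \emph{Disordered arcs and Harer stability}, arXiv:2211.03858.

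\bibitem[KSV95]{KSV}
T.~Kimura, J.~Stasheff, and A.~A. Voronov, \emph{On operad structures of moduli spaces and string theory}, Comm. Math. Phys. \textbf{171} (1995).

\bibitem[Ma26]{Ma}
Z.~Y. Ma, \emph{Optimal homological stability: bounding secondary terms of Cohen--Lenstra moments and $S_d$-fields over $\mathbb{F}_q[t]$}, arXiv:2611.23721.

\bibitem[MS00]{MS}
A.~Milinski and H.-J. Schneider, \emph{Pointed indecomposable Hopf algebras over Coxeter groups}, Contemp. Math. \textbf{267}, Amer. Math. Soc., 2000.

\bibitem[PPZ19]{PPZ}
R.~Pandharipande, A.~Pixton, and D.~Zvonkine, \emph{Tautological relations via $r$-spin structures}, J. Algebraic Geom. \textbf{28} (2019), arXiv:1607.00978.

\bibitem[RW16]{RWRes}
O.~Randal-Williams, \emph{Resolutions of moduli spaces and homological stability}, J. Eur. Math. Soc. \textbf{18} (2016).

\bibitem[RW25]{RWChrom}
O.~Randal-Williams, \emph{A chromatic approach to homological stability}, arXiv:2508.20629.

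\bibitem[SV16]{SV}
D.~\c{S}tefan and C.~Vay, \emph{The cohomology ring of the 12-dimensional Fomin--Kirillov algebra}, Adv. Math. \textbf{291} (2016), arXiv:1404.5101.

\bibitem[Wah13]{Wahl}
N.~Wahl, \emph{Homological stability for mapping class groups of surfaces}, Handbook of Moduli, Vol.~III, International Press, 2013, arXiv:1006.4476.

\end{thebibliography}

\end{document}
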